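\documentclass[a4paper,reqno]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\hypersetup{hidelinks}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PT}{\operatorname{PT}}
\newcommand{\End}{\operatorname{End}}

\title[The unstable Pontryagin--Thom theorem in all ranks]{The unstable Pontryagin--Thom theorem in all ranks and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a real vector bundle $\xi\to X$ of rank $m>n$, Kuroda identified $\pi_{n-m}(X^{-\xi})$ with a bordism group of $n$-manifolds whose tangential structures are actual rather than stable isomorphisms. We remove the hypothesis $m>n$. Outside seven pairs $(n,m)$, the identification holds for every $\xi$ and direct bordism is an equivalence relation. For each of the seven pairs we determine exactly when this remains true. In particular, for $(n,m)=(1,2)$, direct bordism is symmetric if and only if $\xi$ violates the Milnor--Wood inequality.

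The comparison of these groups with ordinary bordism depends on the parity of Euler characteristics. We prove that, for every $k$, a fixed power of each closed manifold of positive dimension is bordant to a $k$-connected manifold. Hence there are $k$-connected closed manifolds of odd Euler characteristic for every $k$, which answers a question of Hoekzema. As an application, infinitely many spheres bound $k$-connected manifolds with a nowhere-zero vector field normal to the boundary.
\end{abstract}

\maketitle

\section{Introduction}

The Pontryagin--Thom theorem describes the homotopy groups of a Thom spectrum by manifolds whose tangent bundles are \emph{stably} identified with a model bundle. Vector fields and plane fields are lost under stabilization, so it is useful to know when the identification can be made without it.

Kuroda \cite[Theorem~1.1]{Kur26} proved that it can when the rank $m$ of the model bundle $\xi\to X$ exceeds the dimension $n$. In that range, $\pi_{n-m}(X^{-\xi})$ is the bordism group of closed $n$-manifolds with a map $g\colon M\to X$ and an isomorphism $TM\oplus\R^{m-n}\cong g^*\xi$, where bordisms also carry unstabilized isomorphisms. He showed further that the existence of a single such bordism, called a \emph{direct bordism}, is a symmetric relation unless $(n,m)=(1,2)$, where it can fail to be \cite[Proposition~1.2]{Kur26}.

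For $m\leq n$, the corresponding structure is an isomorphism $TM\cong g^*\xi\oplus\R^{n-m}$. The universal cases with $m=n$ give Reinhart's vector field bordism \cite{Rei63}, which Ebert identified with homotopy groups of Thom spectra \cite{Ebe13}. For the universal bundles over $BO(m)$ and $BSO(m)$, B\"okstedt--Svane \cite[Theorem~1.1]{BS14} represented every homotopy class by such a manifold when $n$ is odd or $2m>n+1$. They also found the first example in which symmetry fails. For general structures, reversal of bordisms is discussed in \cite[Section~5]{GRW14} and \cite{HSV25}. If one only asks for a structure on $TM\oplus\R$ and allows zigzags of bordisms, the homotopy-theoretic description follows from \cite{GMTW09}. The issue here is to do without both concessions.

In this paper we settle the problem for all $n$, $m$ and $\xi$. Throughout, manifolds are smooth, $X$ is a path-connected space of CW homotopy type, and bundles are numerable. Let $\Omega_n(X;\xi)$ be the commutative monoid of closed $n$-manifolds with an actual structure as above, modulo the equivalence relation generated by direct bordism (Definition~\ref{def:main}). The Pontryagin--Thom construction gives a homomorphism
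\[
\PT\colon\Omega_n(X;\xi)\longrightarrow\pi_{n-m}(X^{-\xi}).
\]

\begin{thm}\label{thm:main}
Let $n,m\geq0$, and let $\xi\to X$ be a real vector bundle of rank $m$. If $(n,m)$ is not one of the seven pairs below, then direct bordism is an equivalence relation and $\PT$ is an isomorphism. For the seven pairs the situation is as follows.
\[
\begin{array}{l|c|c|c}
(n,m)&\text{direct bordism symmetric}&\PT\text{ injective}&\PT\text{ surjective}\\\hline
(0,0)&\text{always}&\text{always}&\text{never}\\
(1,0),(1,1)&\text{always}&\text{Theorem~\ref{thm:circles}}&\text{always}\\
(1,2)&\text{Theorem~\ref{thm:MW}}&\text{always}&\text{always}\\
(2,0),(2,1),(2,2)&\text{always}&\text{always}&\text{Theorem~\ref{thm:surfaces}}
\end{array}
\]
\end{thm}

We begin with the case that Kuroda left undetermined. A rank two bundle $\xi$ \emph{satisfies the Milnor--Wood inequality} if
\[
|\langle e(f^*\xi),[\Sigma_g]\rangle|\leq\max(0,2g-2)
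\]
for every map $f\colon\Sigma_g\to X$ from a closed connected oriented surface of genus $g$ such that $f^*\xi$ is orientable. By \cite{Mil58,Woo71}, this holds whenever the circle bundle of $\xi$ is flat.

\begin{thm}\label{thm:MW}
Let $(n,m)=(1,2)$. Direct bordism is symmetric if and only if $\xi$ does not satisfy the Milnor--Wood inequality. For every $\xi$, two structured $1$-manifolds with the same image under $\PT$ admit direct bordisms to a common third one.
\end{thm}

For $\xi$ of rank two, a \emph{$\xi$-oriented surface} is a closed surface $\Sigma$ with a map $f\colon\Sigma\to X$ and an isomorphism $\det T\Sigma\cong f^*\det\xi$. It has a class in the twisted homology group $H_2(X;\Z^\xi)$. We write $e(\Sigma)\in\Z$ for the value of the Euler class of $\xi$ on this class.

\begin{thm}\label{thm:surfaces}
Let $n=2$ and $m\leq2$, and replace $\xi$ by $\xi\oplus\R^{2-m}$. An element of $\pi_0(X^{-\xi})$ lies in the image of $\PT$ if and only if its image in $H_2(X;\Z^\xi)$ is represented by a $\xi$-oriented surface with $e=\chi$ on each component. The map $\PT$ is surjective if and only if one of the following holds.
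\begin{itemize}
\item[(a)] There is a map $f\colon S^2\to X$ with $TS^2\cong f^*\xi$.
\item[(b)] Every $\xi$-oriented surface has $e=0$, and every one of even Euler characteristic is homologous to a union of $\xi$-oriented tori and Klein bottles.
\end{itemize}
\end{thm}

For the next statement, put $\pi=\pi_1X$, let $w\colon\pi\to\{\pm1\}$ be the orientation character of $\xi$, and let $\pi^+=\ker w$. The group $\pi$ acts on $\pi^+$ by $x\cdot a=xa^{w(x)}x^{-1}$. Put $N=\{y^2\mid w(y)=-1\}$.

\begin{thm}\label{thm:circles}
Let $n=1$ and $m\leq1$. Then $\Omega_1(X;\xi)$ is the abelian group with generators $[a]$, $a\in\pi^+$, and relations
\[
[x\cdot a]=[a],\qquad[a]+[a^{-1}]=0,\qquad[c]=0\quad(c\in N).
\]
The kernel of $\PT$ is generated by the elements $[a]+[b]-[ab]-[1]$. It is zero if and only if either $|\pi^+|\leq2$, or $N$ is a subgroup of index at most two in $\pi^+$ whose complement is empty or a single orbit. For orientable $\xi$, the condition is $|\pi|\leq2$.
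\end{thm}

All seven exceptions occur. For $(1,2)$ take $X$ to be a point. For the other pairs with $n\geq1$, take the trivial bundle over $S^1$ when $n=1$ and over $\Sigma_2$ when $n=2$.

Kuroda compares several of his groups with ordinary bordism for oriented, Spin and String manifolds \cite[Sections~5 and~6]{Kur26}. The answer depends on the dimensions in which the Euler characteristic can be odd. The examples $\mathbb{CP}^2$, $\mathbb{HP}^2$ and $\mathbb{OP}^2$ cover those three structures but no higher one. Hoekzema asked whether an odd Euler characteristic is possible for an $8$-connected manifold, or even for a manifold with $w_i=0$ for $0<i<16$ \cite{Hoe20,Hoe20b}. The question is still listed as open in \cite{HSV25}. Our last theorem answers it for every connectivity.

\begin{thm}\label{thm:odd}
For every $k\geq1$ there is a power of two $q\geq2k+2$ with the following property. For each closed manifold $M$ of positive dimension, the product $M^q$ is unoriented bordant to a closed $k$-connected manifold. In particular, every positive dimension divisible by $2q$ contains a closed $k$-connected manifold of odd Euler characteristic.
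\end{thm}

Some such divisibility is necessary: if $w_i(M)=0$ for $0<i<2^j$ and $\chi(M)$ is odd, then $2^{j+1}$ divides $\dim M$ \cite{Hoe20}. Our proof uses the thick subcategory theorem and gives no explicit value of $q$. In particular, it does not decide whether Hoekzema's bound is sharp.

Section~\ref{sec:prelim} fixes the definitions. Section~\ref{sec:proof} proves Theorem~\ref{thm:main}, and Section~\ref{sec:low} proves the three criteria. Theorem~\ref{thm:odd} is proved in Section~\ref{sec:odd}, which can be read independently. Section~\ref{sec:app} contains the applications.

\section{Tangential bordism and Thom spectra}\label{sec:prelim}

\begin{defi}\label{def:main}
Let $\xi\to X$ have rank $m$. An \emph{actual $\xi$-structure} on a compact $d$-manifold $M$ is a map $g\colon M\to X$ together with a bundle isomorphism
\[
\phi\colon TM\oplus\R^{m-d}\to g^*\xi\quad(d\leq m),\qquad
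\phi\colon TM\to g^*\xi\oplus\R^{d-m}\quad(d\geq m).
\]
Let $(M_i,g_i,\phi_i)$, $i=0,1$, be closed $n$-manifolds with actual structures. A \emph{direct bordism} $M_0\to M_1$ is a compact manifold $W$ with boundary $M_0\sqcup M_1$ and an actual structure $(h,\psi)$ satisfying the following conditions. The map $h$ extends $g_0$ and $g_1$. If $TW|_{M_i}$ is split as $TM_i\oplus\R$, using the outward normal on the source $M_0$ and the inward normal on the target $M_1$, then $\psi|_{M_i}$ equals $\phi_i$ for $n<m$ and $\phi_i\oplus1$ for $n\geq m$.
\end{defi}

For $n<m$ this is Kuroda's definition. For $n\geq m$, nothing changes when $\xi$ is replaced by $\xi\oplus\R^{n-m}$. Cylinders and gluing show that direct bordism is reflexive and transitive, and that homotopic structures are directly bordant.

Replacing all isomorphisms by stable ones gives \emph{stable $\xi$-structures} and \emph{stable bordism}. The classical Pontryagin--Thom theorem says that stable bordism is an equivalence relation whose classes form the group $\pi_{n-m}(X^{-\xi})$; see \cite[Theorem~A.2]{Ebe13}. The map $\PT$ takes an actual structure to its stable class. Thus, if stably bordant actual structures are always directly bordant, then direct bordism is an equivalence relation and $\PT$ is injective.

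We use the following standard consequence of the $(r-1)$-connectivity of $O/O(r)$.

\begin{lemma}[{\cite[Lemma~3.1]{Kur26}}]\label{lem:destab}
Let $(K,A)$ be a CW pair of dimension less than $r$. Suppose that a stable isomorphism between two rank $r$ bundles over $K$ is actual over $A$. Then it is homotopic relative to $A$ to an actual isomorphism.
\end{lemma}

\section{Proof of the unstable Pontryagin--Thom theorem in all ranks}\label{sec:proof}

We attach an integer to each stable structure with one extra summand, and then adjust this integer by surgery. The connected sums involved are those used in \cite{BS14,Kur26}. The low-dimensional exceptions arise because one of them is unavailable for surfaces.

\subsection{The degree}

Let $E\to X$ have rank $d\geq1$, and let $u$ be the unit section of $\R$. A \emph{once-stable structure} on a compact $d$-manifold $W$ consists of a map $h\colon W\to X$ and an isomorphism
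\[
\Psi\colon TW\oplus\R\longrightarrow h^*E\oplus\R
\]
which has the form $\psi\oplus1$ over $\partial W$. By Lemma~\ref{lem:destab}, a stable $E$-structure that is actual over $\partial W$ is represented by a once-stable one. We choose metrics and take $\Psi$ to be an isometry.

The sections $\Psi(u)$ and $u$ of the $d$-sphere bundle $S(h^*E\oplus\R)$ agree over $\partial W$. Their difference class lies in $H^d(W,\partial W;\Z^E)$, and $\det\Psi$ identifies $\Z^E$ with the orientation system of $W$. Evaluation on the fundamental class gives an integer $\deg W$.

To fix its sign, let $\sigma$ be the $E$-component of $\Psi(u)$, perturbed to be transverse to zero in the interior. At a zero $p$ of $\sigma$, the map $\Psi$ restricts to an isometry $a_p\colon T_pW\to E_{h(p)}$. Put
\begin{equation}\label{eq:deg}
i_p=\operatorname{sign}\det(a_p^{-1}d\sigma_p),\qquad\deg W=\sum_{\Psi_p(u)=-u}i_p.
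\end{equation}
For a closed hypersurface in $\R^{d+1}$, this is the degree of the Gauss map.

\begin{lemma}\label{lem:zero}
If $W$ is connected and $\deg W=0$, then $\Psi$ is homotopic relative to $\partial W$ to an isomorphism of the form $\psi\oplus1$.
\end{lemma}

\begin{proof}
The difference class vanishes, and it is the only obstruction to a homotopy from $\Psi(u)$ to $u$ relative to $\partial W$. Lift this homotopy fiberwise along $O(d+1)\to S^d$.
\end{proof}

\begin{lemma}\label{lem:handle}
Let $V$ be obtained from $W\times[0,1]$ by attaching a $j$-handle to the interior of $W\times\{1\}$, and let $W'$ be the new end. Suppose that $(h,\Psi)$ extends to an isomorphism $TV\cong h^*E\oplus\R$. Then the induced once-stable structure on $W'$ satisfies $\deg W'=\deg W+(-1)^j$.
\end{lemma}

\begin{proof}
Let $Y$ be the nowhere-zero vector field on $V$ corresponding to $u\in E\oplus\R$. Let $Z$ be a gradient-like field with a single zero, of Morse index $j$, which points in the direction of $[0,1]$ along $\partial V$. The two fields agree on $\partial W\times[0,1]$.

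The obstructions to extending $Z|_{\partial V}$ and $Y|_{\partial V}$ without zeros are $(-1)^j$ and $0$. Their difference is the value on $\partial V$ of the difference class of $Z$ and $Y$. Over $W$ and $W'$, the structure carries $Z$ to $\Psi(u)$ and $Y$ to $u$. Hence $(-1)^j=\pm(\deg W'-\deg W)$, with a sign depending only on $d$. Taking $W=\varnothing$ and $V=D^{d+1}$ shows that the sign is positive.
\end{proof}

\subsection{Changing the degree}

After a homotopy, a once-stable structure is the constant one on a small coordinate disk. Since $X$ is path-connected, we may arrange that this disk maps to the basepoint. Handles embedded in $\R^{d+1}$ above one or two such disks inherit the standard trivialization. Lemma~\ref{lem:handle} therefore gives once-stable structures with
\begin{align}
\deg\bigl(W\#(S^1\times S^{d-1})\bigr)&=\deg W-1&&(d\geq2),\label{eq:down}\\
\deg\bigl(W\#(S^2\times S^{d-2})\bigr)&=\deg W+1&&(d\geq3),\label{eq:up}\\
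\deg(W\#P)&=\deg W+\deg P-1&&(d\geq1),\label{eq:sum}
\end{align}
for any nonempty once-stable $W$ and $P$. The traces of the surgeries are stable bordisms relative to the boundary, starting from $W$ in the first two cases and from $W\sqcup P$ in the third. In the stated ranges, the first two operations preserve connectedness.

\begin{prop}\label{prop:realize}
Let $W$ be a connected $d$-manifold with a once-stable structure, where $d\geq2$. Suppose that $d\geq3$ or $\deg W\geq0$. Then $W$ is stably bordant relative to $\partial W$ to a manifold with an actual $E$-structure extending the given one over $\partial W$.
\end{prop}

\begin{proof}
Use \eqref{eq:down} and, if $d\geq3$, also \eqref{eq:up} to reach degree zero. Then apply Lemma~\ref{lem:zero}.
\end{proof}

\begin{lemma}\label{lem:cospan}
Let $(n,m)=(1,2)$, and let $M_0,M_1$ be stably bordant actual structures. Then there are direct bordisms $M_0\to M_1\sqcup C$ and $M_1\to M_1\sqcup C$ for some $C$.
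\end{lemma}

\begin{proof}
Take a once-stable bordism from $M_0$ to $M_1$. Components of nonnegative degree can be made actual by Proposition~\ref{prop:realize}. Let $W$ be a component of degree $-j<0$.

A map $(D^2,\partial D^2)\to(S^2,u)$ of any degree lifts to $SO(3)$. So there is a disk $D$ with constant map to $X$ and a once-stable structure of degree $j+1$. Regard its boundary $C_W$ as a target. Proposition~\ref{prop:realize}, applied to $D$, gives a direct bordism $\varnothing\to C_W$. By \eqref{eq:sum}, the surface $W\#D$ has degree zero, so it is a direct bordism with the additional target $C_W$. Let $C$ be the union of the circles $C_W$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We prove the general assertion and all table entries reading ``always'' or ``never''. The cases with $n<m$ are Kuroda's, and are included because they take only a few lines.

\emph{Symmetry and injectivity.} Let $W$ be a stable bordism between actual structures.
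\begin{itemize}
\item If $m\geq n+2$, Lemma~\ref{lem:destab} makes $W$ a direct bordism.
\item If $m\leq n+1$ and $n\geq2$, apply Proposition~\ref{prop:realize} to each component, with $E=\xi\oplus\R^{n+1-m}$ and $d=n+1\geq3$.
\item If $(n,m)=(0,1)$, the determinant of the stable isomorphism is an actual structure on $W$ with the required boundary values.
\end{itemize}
In these cases stable bordism implies direct bordism, which gives both properties. For $(n,m)=(1,2)$, injectivity follows from Lemma~\ref{lem:cospan}. For $m\leq n$, composing $\psi$ with $-1$ on the last trivial summand interchanges source and target, so direct bordism is symmetric. For $(n,m)=(0,0)$, every arc in a direct bordism joins the source to the target. Hence $\PT$ is the inclusion of the nonnegative integers in $\Z$.

\emph{Surjectivity.} For $n<m$ this is Lemma~\ref{lem:destab}. For $m\leq n$ and $n\geq3$, apply Proposition~\ref{prop:realize} to the components of a closed representative, with $E=\xi\oplus\R^{n-m}$.

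It remains to treat $n=1$ and $m\leq1$. Let $M$ be a once-stable circle. Changing $\Psi$ by an even element of $\pi_1SO(2)$ preserves the stable structure and changes the degree by an arbitrary even number. So we may assume that $\deg M\in\{0,1\}$. In degree zero, apply Lemma~\ref{lem:zero}. In degree one, let $C$ be a circle with constant map and an actual structure. Its class is the image of $\eta\in\pi_1^s$, so $2[C]=0$. By \eqref{eq:sum}, $M\#C$ has degree zero, and $[M]=[M\#C]+[C]$ is a sum of actual classes. \qed

\section{The exceptional dimensions}\label{sec:low}

\subsection{Structures on surfaces}

Let $E\to X$ have rank two. Let $W$ be a compact connected surface with a map $h\colon W\to X$ and an \emph{$E$-orientation} $\det TW\cong h^*\det E$. Suppose that a compatible isomorphism $TW\cong h^*E$ is given over $\partial W$. The only obstruction to a compatible extension over $W$ is an integer
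\[
\delta(W)\in H^2(W,\partial W;\pi_1SO(2))\cong\Z,
\]
where the coefficients are twisted by $w_1(W)$. It is the Euler number of $TW$ minus that of $h^*E$, both taken relative to corresponding nowhere-zero sections over $\partial W$.

\begin{lemma}\label{lem:surface}
\textup{(a)} A compatible actual extension exists if and only if $\delta(W)=0$. A compatible stable extension exists if and only if $\delta(W)$ is even.

\textup{(b)} If $W$ is closed, then $\delta(W)=\chi(W)-e(W)$, and every compatible once-stable structure has degree $\frac12(\chi(W)-e(W))$.

\textup{(c)} If $E=\lambda\oplus\R$ and the boundary isomorphism takes the normal to $\pm u$, then $\delta(W)=\chi(W)$.
\end{lemma}

\begin{proof}
The stable obstruction is the image of $\delta(W)$ under $\pi_1SO(2)\to\pi_1SO=\Z/2$. This proves (a). The values of $\delta$ in (b) and (c) follow from the Poincar\'e--Hopf theorem.

To compute the degree, let $\tau$ be the $TW$-component of $\Psi^{-1}(u)$. Both $\tau$ and $\sigma$ vanish exactly at the points $p$ where $\Psi_p(u)=\epsilon_pu$ with $\epsilon_p=\pm1$. Orthogonality of $\Psi$ gives $d\tau_p=-\epsilon_pa_p^{-1}d\sigma_p$. Since the dimension is two, $\tau$ has index $i_p$ at $p$. Since $\det\Psi_p=\epsilon_p\det a_p$, the section $\sigma$ has index $\epsilon_pi_p$. Thus $\chi(W)-e(W)=\sum_p(1-\epsilon_p)i_p=2\deg W$ by \eqref{eq:deg}.
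\end{proof}

\subsection{Symmetry and the Milnor--Wood inequality}

\begin{proof}[Proof of Theorem~\ref{thm:MW}]
The last assertion is Lemma~\ref{lem:cospan}.

Suppose that $f\colon\Sigma_g\to X$ violates the inequality. Choose the $\xi$-orientation so that $e(\Sigma_g)<\min(0,\chi(\Sigma_g))$. If $g\geq1$, let $P$ be a connected fourfold cover of $\Sigma_g$. If $g=0$, let $P$ be the sphere mapped to $X$ through a self-map of degree four. In both cases $\chi(P)-e(P)$ is even and at least $4$. By Lemma~\ref{lem:surface}, $P$ has a once-stable structure of degree at least two.

By \eqref{eq:sum}, connected sum with $P$ raises the degree. Given any stable bordism between actual structures, we can therefore make the degree of every component nonnegative. Proposition~\ref{prop:realize} then gives a direct bordism with the same source and target. Since stable bordism is symmetric, so is direct bordism.

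Conversely, let $W_0$ be a surface of genus two with an open disk removed. Give it the constant map to $X$ and a parallelization, as in the example of \cite{BS14}. This is a direct bordism $\varnothing\to C$ for a structured circle $C$. If direct bordism is symmetric, there is a direct bordism $W\colon C\to\varnothing$, which we may take to be connected. The closed surface $Z=W_0\cup W$ has an actual structure, so $e(Z)=\chi(Z)$.

The map $Z\to X$ factors through the collapse $Z\to\Sigma=Z/W_0$, and the closed surface $\Sigma$ inherits a $\xi$-orientation. We have
\[
e(\Sigma)=e(Z)=\chi(Z)=\chi(\Sigma)-4.
\]
Since $\chi(\Sigma)\leq2$, it follows that $e(\Sigma)<\min(0,\chi(\Sigma))$. If $\Sigma$ is orientable, it violates the Milnor--Wood inequality. Otherwise its orientation cover does.
\end{proof}

\subsection{Classes represented by surfaces}

\begin{proof}[Proof of Theorem~\ref{thm:surfaces}]
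Let $\mu\colon\pi_0(X^{-\xi})\to H_2(X;\Z^\xi)$ send a structured surface to its homology class. We first show that $\ker\mu$ lies in the image of $\PT$.

By the Atiyah--Hirzebruch spectral sequence, $\ker\mu$ is an extension of a quotient of $H_1(X;\pi_1^s)$ by a quotient of $H_0(X;\pi_2^s)$. The latter is generated by the torus with its Lie framing and constant map, which is actual. For a loop $\gamma\colon S^1\to X$, write $\gamma^*\xi\cong\R\oplus\ell$ with $\ell$ a line bundle. The circle bundle $S(\ell\oplus\R)\to S^1$ has tangent bundle isomorphic to the pullback of $\R\oplus\ell$, so its total space has an actual structure. Its fiber has the Lie framing, so it represents $[\gamma]\otimes\eta\in H_1(X;\pi_1^s)$. These classes generate $\ker\mu$ as a group. As $\ker\mu$ is a torsion group, they generate it as a monoid.

Thus membership in the image of $\PT$ depends only on the image under $\mu$. The description of the image now follows from Lemma~\ref{lem:surface}.

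Suppose that (a) holds, and let $S$ be a sphere with an actual structure. Reversing $u$ gives a once-stable sphere $\overline S$ with $[\overline S]=-[S]$ and $e(\overline S)=-2$, so $\deg\overline S=2$. For a closed connected once-stable surface $W$, the connected sum $W_j$ of $W$ with $j$ copies of $\overline S$ has degree $\deg W+j$. For large $j$, Proposition~\ref{prop:realize} shows that $[W]=[W_j]+j[S]$ is in the image of $\PT$.

Suppose that (b) holds. A surface with a stable structure has $\chi\equiv e=0\pmod2$. It is therefore homologous to a union of tori and Klein bottles, each with $e=\chi=0$. Again $\PT$ is surjective.

Finally, suppose that $\PT$ is surjective and (a) fails. Then neither $S^2$ nor $\mathbb{RP}^2$ has an actual structure. Hence every component of an actual surface satisfies $e=\chi\leq0$. So the homomorphism $e\circ\mu$ is nonpositive on a group, and must vanish. It follows that all actual surfaces are unions of tori and Klein bottles.

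Let $\Sigma$ be a $\xi$-oriented surface. By connected sums we may make it connected without changing its homology class or the parity of $\chi$. By Lemma~\ref{lem:surface}, $\Sigma\#\Sigma$ has a stable structure, so $2e(\Sigma)=0$. If $\chi(\Sigma)$ is even, then $\Sigma$ itself has a stable structure, and it is homologous to an actual surface by surjectivity. This is (b).
\end{proof}

\subsection{Circles with an actual structure}

\begin{proof}[Proof of Theorem~\ref{thm:circles}]
We may assume that $\xi$ is a line bundle. Orient its fiber over the basepoint. Given a circle with an actual structure, choose a path joining it to the basepoint. The structure then orients the circle, and we obtain an element $a\in\pi^+$. Changing the path replaces $a$ by some $x\cdot a$. Thus structured circles, up to diffeomorphism and homotopy, correspond to the orbits of $\pi$ in $\pi^+$. Changing a boundary circle from a source to a target replaces $a$ by $a^{-1}$.

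Let $W$ be a compact connected surface with $\det TW\cong h^*\xi$, and let $a_1,\dots,a_r$ be its boundary circles, regarded as sources. By Lemma~\ref{lem:surface}, $W$ can be made a direct bordism if and only if $\chi(W)=0$, and a stable bordism if and only if $\chi(W)$ is even. The connected direct bordisms with nonempty boundary are therefore annuli and M\"obius bands. Annuli give the relations $[a]+[a^{-1}]=0$. M\"obius bands give $[y^2]=0$ for $w(y)=-1$. This proves the presentation. Note that $2[1]=0$.

Let $K$ be the subgroup generated by the elements $[a]+[b]-[ab]-[1]$. A sphere with four holes and boundary $a,b,(ab)^{-1},1$ has Euler characteristic $-2$, so $K\subset\ker\PT$. For the converse, we claim that every $W$ as above satisfies
\[
[a_1]+\dots+[a_r]\equiv\chi(W)[1]\pmod K.
\]
This holds for disks, pairs of pants and M\"obius bands. Any $W$ can be cut into such pieces, and the two sides of each cutting circle cancel. This proves the claim. The components of a stable nullbordism have even Euler characteristic, so $\ker\PT=K$.

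Thus $\PT$ is injective if and only if $a\mapsto[a]-[1]$ is a homomorphism. This is so when $|\pi^+|\leq2$, so assume $|\pi^+|\geq3$. By the presentation, $\Omega_1(X;\xi)$ has one cyclic summand for each unordered pair $\{O,O^{-1}\}$ of orbits outside $N$. The summand is $\Z/2$ if $O=O^{-1}$ and $\Z$ otherwise.

Suppose that $K=0$, and choose $a,b$ with $a,b,ab\neq1$. If $1\notin N$, then $[a]+[b]-[ab]-[1]$ has a nonzero component in the summand of $\{1\}$, which is impossible. So $[1]=0$, and $a\mapsto[a]$ is a surjective homomorphism with kernel $N$. Each of its nonzero values generates one of the summands. Hence $\Omega_1(X;\xi)$ has order at most two, which gives the stated condition on $N$. Conversely, under that condition $a\mapsto[a]$ is the quotient homomorphism $\pi^+\to\pi^+/N$, and $K=0$.
\end{proof}

\section{Euler characteristics of highly connected manifolds}\label{sec:odd}

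Fix $k\geq1$. We map a Thom spectrum $R$ over a highly connected space to $MU$, and show that powers of complex bordism classes lift to $R$ modulo $2$. The first step is to split $R$ into copies of $BP$ after smashing with a finite spectrum $F$. This way of studying the connective covers of $BO$ goes back to Hovey \cite{Hov97} and Hovey--Ravenel \cite{HR95}; see also Carrick \cite{Car24}. The splitting produces a twisted self-map of $F$, and we obtain the desired class from its characteristic polynomial.

In this section $H_*$ denotes homology with coefficients in $\F_2$. Spectra are localized at $2$ until the last step. Let $\mathcal P=\mathcal A/(\mathrm{Sq}^1)=H^*BP$ be the even quotient of the Steenrod algebra, and let $\Gamma=\F_2[\xi_1^2,\xi_2^2,\dots]$ be its dual. The Hopf algebra $\mathcal P$ is the union of the finite sub-Hopf algebras $\mathcal P(j)$ generated by $\mathrm{Sq}^2,\dots,\mathrm{Sq}^{2^{j+1}}$. We use four known results.

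\begin{itemize}
\item[(W)] The integral homology of $\Omega^\infty\Sigma^{2k}MU$ is free, of finite type, and concentrated in even degrees \cite{Wil73,RW77}.
\item[(S)] For every $j$ there is a nonzero finite $2$-local spectrum with only even cells whose cohomology is free over $\mathcal P(j)$. It is given by J.~Smith's idempotent construction \cite[Section~3]{Car24}; compare \cite[Appendix~C]{Rav92}.
\item[(T)] A finite $2$-local spectrum with nonzero rational homology generates a thick subcategory containing the $2$-local sphere \cite{HS98}.
\item[(N)] In a cocommutative Hopf algebra over a field, a left ideal that is also a coideal is generated by the augmentation ideal of a sub-Hopf algebra \cite{New75}.
\end{itemize}

\subsection{A Thom spectrum with even cells}

Let $B=\Omega^\infty\Sigma^{2k}MU$, a $(2k-1)$-connected space. The Conner--Floyd orientation and the Bott map give $\Sigma^{2k}MU\to\Sigma^{2k}ku\to\Sigma^2ku$, and hence an infinite loop map $B\to BU$. Its Thom spectrum $R$ is a commutative ring spectrum with a ring map to $MU$. By (W), the homology of $R$ is even, so $S=H_*R$ is a $\Gamma$-comodule algebra. Consider the maps of comodule algebras
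\[
S\longrightarrow H_*MU=\F_2[b_1,b_2,\dots]\longrightarrow\Gamma,
\]
where the second is the surjection induced by the Thom class. Let $C\subset H_*MU$ and $D\subset\Gamma$ be the images of $S$, and let $D^+$ be the positive-degree part of $D$.

\begin{lemma}\label{lem:image}
The ring $C$ contains the $2^{k-1}$-th power of every element of $H_*MU$. The algebra $\overline\Gamma=\Gamma/D^+\Gamma$ is finite-dimensional.
\end{lemma}

\begin{proof}
The product of the $k$ Euler classes in $MU^{2k}((\mathbb{CP}^\infty)^k)$ gives a map $(\mathbb{CP}^\infty)^k\to B$. Its composite to $BU$ classifies $\pm\prod_i(L_i-1)$. Put $b(t)=1+\sum b_it^i$ and $t_I=\sum_{i\in I}t_i$. By the Thom isomorphism, $C$ contains all coefficients of the series
\[
\Theta(t_1,\dots,t_k)=\prod_{I\subset\{1,\dots,k\}}b(t_I)^{(-1)^{|I|}}
\]
and of its inverse. (This is the series familiar from \cite{AHS01}.) In characteristic two, $\Theta(t,\dots,t)^{-1}=b(t)^{2^{k-1}}$. This proves the first assertion.

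Let $j\geq k$. Modulo decomposables, the part of $\Theta$ of degree $2^j-1$ in the $t_i$ is $b_{2^j-1}\sum_It_I^{2^j-1}$. The monomial
\[
t_1t_2^2\cdots t_{k-1}^{2^{k-2}}t_k^{2^j-2^{k-1}}
\]
occurs only for $I=\{1,\dots,k\}$. Its multinomial coefficient is odd, because the exponents have disjoint binary digits. So $C$ contains $b_{2^j-1}$ modulo decomposables, and $D$ contains $\xi_j^2$ modulo decomposables. Hence $\overline\Gamma$ is generated by $\xi_1^2,\dots,\xi_{k-1}^2$. These are nilpotent in $\overline\Gamma$ by the first assertion.
\end{proof}

The dual of $D$ is $\mathcal P/\operatorname{Ann}(U)$, where $U\in H^0R$ is the Thom class. The annihilator is a left ideal and a coideal. By (N), the dual of $D$ is therefore $\mathcal P\otimes_{\mathcal Q}\F_2$ for a sub-Hopf algebra $\mathcal Q$, and $\mathcal Q$ is dual to $\overline\Gamma$. By Lemma~\ref{lem:image}, $\mathcal Q$ is finite, so it lies in some $\mathcal P(j)$.

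Choose $F$ as in (S) for this $j$. Put $V=H_*F$ and $r=\dim V$. A connected Hopf algebra is free over each sub-Hopf algebra \cite{MM65}, so $H^*F$ is free over $\mathcal Q$. Hence
\[
(\mathcal P\otimes_{\mathcal Q}\F_2)\otimes H^*F\cong\mathcal P\otimes_{\mathcal Q}H^*F
\]
is free over $\mathcal P$. Dually, $D\otimes V$ is a cofree $\Gamma$-comodule.

\begin{lemma}\label{lem:cofree}
Let $\mathcal N$ be an $S$-module in $\Gamma$-comodules, bounded below and of finite type. Then $\mathcal N\otimes V$ is cofree. Moreover, $R\wedge F$ and $R\wedge F^\vee\wedge F$ are wedges of even suspensions of $BP$, where $F^\vee$ is the dual of $F$.
\end{lemma}

\begin{proof}
Let $K=\ker(S\to D)$. The filtration $K^i\mathcal N$ is finite in each degree. Each quotient $\mathcal N_i=K^i\mathcal N/K^{i+1}\mathcal N$ is a $D$-module in comodules, hence a comodule retract of $D\otimes\mathcal N_i$. So $\mathcal N_i\otimes V$ is a retract of the cofree comodule $\mathcal N_i\otimes D\otimes V$. The dual of $\mathcal N\otimes V$ thus has an exhaustive increasing filtration with projective quotients. It is projective and bounded below, and therefore free.

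Taking $\mathcal N=S$ and $\mathcal N=S\otimes V^*$ shows that the two spectra have $\mathcal P$-free cohomology. Their $2$-local homology is free and even, so every mod $2$ cohomology class lifts to $BP$-cohomology. Lifts of a $\mathcal P$-basis define a map to a wedge of suspensions of $BP$. This map is an isomorphism on mod $2$ cohomology, and hence an equivalence.
\end{proof}

\subsection{Lifting powers}

Write $r=2^ar'$ with $r'$ odd. Let $E_j^{s}$ denote the filtration $s$ part of the Adams--Novikov spectral sequence of $R$, so that $E_2^0$ consists of the primitives in $BP_*R$.

\begin{lemma}\label{lem:primitive}
Let $x\in\pi_*MU$ have Hurewicz image $\bar x\in H_*MU$. Then there is an element $z\in E_2^0$ whose image under $BP_*R\to H_*MU$ is $\bar x^{2^{k-1+a}}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:image}, $c=\bar x^{2^{k-1}}$ is a primitive of $C$. Let $J=\ker(S\to C)$, and consider the exact sequence of comodules
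\[
0\to J\otimes\End V\to S\otimes\End V\to C\otimes\End V\to0.
\]
Its first term is cofree by Lemma~\ref{lem:cofree}, so the sequence splits. Hence $c\otimes\mathrm{id}$ lifts to a primitive in $H_*(R\wedge F^\vee\wedge F)$. In a wedge of suspensions of $BP$, every primitive is a Hurewicz image. We obtain a map $y\colon\Sigma^{|c|}F\to R\wedge F$, which extends to an $R$-linear self-map of $R\wedge F$. After base change to $MU$, it acts on $H_*(MU\wedge F)=H_*MU\otimes V$ as multiplication by $c$.

The ring $A=BP_*R$ is even and commutative. Since $F$ has even cells, $\mathcal E=BP_*(R\wedge F)$ is a free $A$-module of rank $r$. Define
\[
z=\operatorname{tr}\bigl(\Lambda^{2^a}y\colon\Lambda^{2^a}_A\mathcal E\to\Lambda^{2^a}_A\mathcal E\bigr)\in A,
\]
which up to sign is a coefficient of the characteristic polynomial of $y$.

Consider the two unit maps $A\to\pi_*(BP\wedge BP\wedge R)$. Extending the scalars of $(\mathcal E,y)$ along either one gives the same module $\pi_*(BP\wedge BP\wedge R\wedge F)$, with the same endomorphism. So the two maps agree on $z$, which means that $z$ is primitive. Extending scalars along $A\to H_*MU$ shows that $z$ maps to $\binom r{2^a}c^{2^a}$. The binomial coefficient is odd.
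\end{proof}

The next lemma is the familiar argument by vanishing lines and the Leibniz rule; compare \cite{HS98} and \cite[Proposition~2.32]{Car24}.

\begin{lemma}\label{lem:survive}
There is an integer $s$ such that, for every $z\in E_2^0$, the power $z^{2^{as}}$ lies in the image of $\pi_*R\to BP_*R$.
\end{lemma}

\begin{proof}
Let $I$ be the fiber of $\mathbb S\to BP$. Consider the finite spectra $Y$ for which $I^{\wedge s}\wedge R\wedge Y\to R\wedge Y$ is null for some $s$. They form a thick subcategory. It contains $F$, because $R\wedge F$ is a $BP$-module. By (T) it contains $\mathbb S$; fix a corresponding $s\geq1$.

Suppose that $d_1,\dots,d_s$ vanish on an element of $BP_*R$. Then its boundary in $\pi_*(I\wedge R)$ lifts to $\pi_*(I^{\wedge(s+1)}\wedge R)$, and is therefore zero. So the element comes from $\pi_*R$.

The composite $\mathbb S\to F^\vee\wedge F\to\mathbb S$ is multiplication by $\chi(F)=r$. By Lemma~\ref{lem:cofree}, the $E_2$-term of $R\wedge F^\vee\wedge F$ vanishes in positive filtration. Hence $2^a$ annihilates $E_j^t$ for all $t>0$ and $j\geq2$. For $z'\in E_j^0$, the Leibniz rule gives
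\[
d_j\bigl((z')^{2^a}\bigr)=2^a(z')^{2^a-1}d_jz'=0.
\]
By induction, $d_1,\dots,d_s$ vanish on $z^{2^{as}}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
Choose a power of two $q\geq2k+2$ divisible by $2^{k+a+as}$. It depends only on $k$. By Milnor \cite{Mil65}, $M\times M$ is unoriented bordant to a stably complex manifold. Let $x\in\pi_*MU$ be its class.

By Lemmas~\ref{lem:primitive} and~\ref{lem:survive}, some element of $\pi_*R$ has image $\bar x^{q/2}$ in $H_*MU$. After multiplication by an odd integer, it comes from the unlocalized Thom spectrum. It is then represented by a closed manifold $M'$ whose stable normal bundle is pulled back from $B$. The mod $2$ Chern numbers of $M'$ are those of $x^{q/2}$. So $M'$ and $M^q$ have the same Stiefel--Whitney numbers and are bordant.

The space $B$ is $k$-connected and of finite type, and $\dim M'\geq2k+2$. Surgery below the middle dimension \cite{Kre99} makes $M'\to B$ a $(k+1)$-connected map without changing the bordism class. Then $M'$ is $k$-connected. For the last assertion take $M=\mathbb{RP}^{2j}$, and recall that the parity of $\chi$ is a bordism invariant.
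\end{proof}

\section{Applications}\label{sec:app}

\subsection{Vector fields}

The following removes the restriction ``$n$ odd or $2m>n+1$'' from \cite[Theorem~1.1]{BS14}.

\begin{cor}
Let $n\geq1$ and $0\leq m\leq n$. Let $L$ be the universal bundle over $X=BO(m)$ or $X=BSO(m)$. Then every element of $\pi_{n-m}(X^{-L})$ is represented by a closed $n$-manifold with $n-m$ independent tangent vector fields, oriented in the second case.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:main}, only $n=2$ needs checking. If $m=2$, condition (a) of Theorem~\ref{thm:surfaces} holds. If $m\leq1$, the Euler class vanishes and $X$ is contractible or $\mathbb{RP}^\infty$. In the latter case $H_2(X;\Z^L)=\Z/2$ is detected by $w_1^2$, that is, by the parity of $\chi$. So condition (b) holds.
\end{proof}

\subsection{Plane bundles over surfaces}

\begin{cor}
Let $\xi\to\Sigma_g$ be an oriented plane bundle with Euler number $e$. Direct bordism of $1$-manifolds with actual $\xi$-structures is symmetric if and only if $|e|>\max(0,2g-2)$.
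\end{cor}

\begin{proof}
If $|e|>\max(0,2g-2)$, the identity map violates the Milnor--Wood inequality. Otherwise the inequality holds for every map $f\colon\Sigma_h\to\Sigma_g$, by Kneser's estimate $|\deg f|\max(0,2g-2)\leq\max(0,2h-2)$ \cite{Kne30}. Apply Theorem~\ref{thm:MW}.
\end{proof}

For $g\geq1$, the bundles with $e=0$ and $e=2g$ are stably isomorphic but give different answers. Thus symmetry cannot be decided from the Thom spectrum $X^{-\xi}$.

\subsection{Highly connected manifolds with spherical boundary}

Let $BH$ be the $k$-connected cover of $BO$, and let $\Omega_*^H$ be the corresponding bordism theory. Let $L_n$ be the universal bundle over $BH(n)=BO(n)\times^h_{BO}BH$. Kuroda determined when a sphere bounds an oriented, Spin or String manifold with a line field normal to the boundary \cite[Theorem~6.1]{Kur26}. We obtain existence at every stage of the Whitehead tower, even with a vector field.

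\begin{cor}
Let $k$ and $q$ be as in Theorem~\ref{thm:odd}, and let $n>0$ satisfy $n\equiv-1\pmod{2q}$.
\begin{itemize}
\item[(a)] The sphere $S^n$ bounds a compact $k$-connected manifold with a nowhere-zero vector field normal to the boundary.
\item[(b)] There are isomorphisms $\pi_0\bigl(BH(n)^{-L_n}\bigr)\cong\Omega_n(BH(n);L_n)\cong\Omega_n^H$.
\end{itemize}
\end{cor}

\begin{proof}
Theorem~\ref{thm:odd} gives a closed $k$-connected $(n+1)$-manifold of odd Euler characteristic. The products $S^i\times S^{n+1-i}$ for $i=k+1,k+2$ are $k$-connected, and connected sum with them changes $\chi$ by $2$ and $-2$, in some order. So connected sum with closed $k$-connected manifolds can change the Euler characteristic of an $(n+1)$-manifold by any integer.

Applied to $D^{n+1}$, this gives a $k$-connected manifold with boundary $S^n$ and $\chi=0$. The converse of the Poincar\'e--Hopf theorem now gives (a).

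The first isomorphism in (b) is Theorem~\ref{thm:main}. Up to homotopy, an actual $L_n$-structure on an $n$-manifold is the same as an $H$-structure. So the forgetful homomorphism $\Omega_n(BH(n);L_n)\to\Omega_n^H$ is onto. Given an $H$-nullbordism $W$, use the same connected sums to make $\chi$ vanish on each component. The outward normal then extends to a nowhere-zero vector field. Its orthogonal complement is a rank $n$ bundle with an $H$-structure extending that of $T\partial W$. This makes $W$ a direct bordism, so the homomorphism is injective.
\end{proof}

\end{document}
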